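# Asymptotic stability of Zakharov–Kuznetsov solitons in all dimensions and for all subcritical powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground-state solitary waves of the generalized Zakharov–Kuznetsov equation are asymptotically stable in the energy space for every dimension $d\ge2$ and every power $1<p<1+4/d$. Earlier stability theorems treat the quadratic equation in dimensions two and three, and rely on numerically checked spectral conditions. Our proof uses no numerics. It combines the virial–Kato method of Cuccagna and Maeda with a new spectral theorem: for $d\geq 2$ and any real, exponentially decaying potential $V$, the operator $\partial_1(-\Delta+1-V)$ has no nonzero imaginary eigenvalue.

## 1. Introduction

Consider
$$\partial_tu+\partial_1\big(\Delta u+f(u)\big)=0,\qquad x=(x_1,x')\in\mathbb R\times\mathbb R^{d-1},\quad d\ge2,\tag{1.1}$$
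where $f(s)=|s|^{p-1}s$ or $f(s)=|s|^p$. Put $F(s)=sf(s)/(p+1)$, $e(u)=\frac12|\nabla u|^2-F(u)$ and $E(u)=\int e(u)$.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$, and let $Q_c(x)=c^{1/(p-1)}Q(\sqrt c\,x)$. The solitary waves $Q_c(x-cte_1)$ are orbitally stable for $p<1+4/d$ and unstable for $p>1+4/d$ (de Bouard [dB]). We study their asymptotic stability. Write
$$L=-\Delta+1-pQ^{p-1},\qquad \Lambda Q=\partial_cQ_c|_{c=1}.$$

### 1.1 Previous results

For $d=1$, asymptotic stability is due to Pego and Weinstein [PW2], Martel and Merle [MM], and, for all $1<p<5$, Cuccagna and Maeda [CM]. For $d\ge2$ the best results I know are the following.

- Côte, Muñoz, Pilod and Simpson [CMPS] treated $d=2$, $p=2$, with convergence in $H^1(x_1>\beta t)$. They use the numerically checked inequality $\langle L^{-1}\Lambda Q,\Lambda Q\rangle<0$, which fails for $d=3$, $p=2$. Their linear Liouville theorem covers $d=2$ and $2\le p<p_2$ for some $p_2<3$. They pose the extension to all powers as a problem.
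- Farah, Holmer, Roudenko and Yang [FHRY] treated $d=3$, $p=2$, with $L^2$ convergence in conical regions. They check the positivity of a virial operator numerically.
- Pilod and Valet [PV] extended these two results to finite sums of solitons.
- Holmer and Roudenko [HR] reduced a virial estimate and a rigidity theorem for the *linearized* equation in $d=2$ to spectral conditions, which they checked numerically for $1.1\le p\le3$. They describe asymptotic stability for $1<p<3$ as expected.

### 1.2 New results

Well-posedness in $H^1$ is not known for general $p$. We therefore use a class of weak solutions that exist for all data. They are defined by local conservation inequalities, like suitable weak solutions of the Navier–Stokes equations.

Let $\varphi_b(s)=1+\tanh(bs)$ for $b>0$. A *weight* is a function
$$\psi(t,x)=\varphi_b(\nu\cdot x-\sigma(t)),\qquad \nu_1=1,\quad|\nu|<2,\quad\sigma\in C^1,\quad\dot\sigma\ge0 .$$
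Primes on $\psi$ denote $x_1$-derivatives. We have
$$0<\psi'\le2b\psi,\qquad|\psi''|\le2b\psi',\qquad|\psi'''|\le4b^2\psi'.\tag{1.2}$$
Smooth solutions satisfy $\frac d{dt}\int\psi u^2=\Phi_\psi(u)$ and, when $\nu=e_1$, $\frac d{dt}\int\psi e(u)=\Psi_\psi(u)$, where
$$\Phi_\psi(u)=\int(\partial_t\psi+|\nu|^2\psi''')u^2-\psi'\big(|\nabla u|^2+2\partial_1u\;\nu\cdot\nabla u\big)+2p\,\psi'F(u),$$
$$\Psi_\psi(u)=\int\partial_t\psi\,e(u)+\tfrac12\psi'''(\partial_1u)^2+\psi'\Big(f'(u)(\partial_1u)^2-|\nabla\partial_1u|^2-\tfrac12(\Delta u+f(u))^2\Big).$$

**Definition.** A real distributional solution $u\in C([0,\infty);L^2)\cap L^\infty(0,\infty;H^1)$ of (1.1) with $u(0)=u_0$ is *suitable* if the following hold for all $t>0$.

- **(S1)** $\|u(t)\|_2=\|u_0\|_2$ and $E(u(t))\le E(u_0)$.
- **(S2)** For every weight, $\big[\int\psi u^2\big]_0^t\le\int_0^t\Phi_\psi(u)$.
- **(S3)** For every weight with $\nu=e_1$, the functions $\sqrt{\psi'}\,\nabla\partial_1u$ and $\sqrt{\psi'}(\Delta u+f(u))$ lie in $L^2((0,t)\times\mathbb R^d)$, and $\big[\int\psi e(u)\big]_0^t\le\int_0^t\Psi_\psi(u)$.

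**Proposition 1.** *Let $1<p<1+4/d$.*

*(a) Every $u_0\in H^1$ has a suitable solution.*

*(b) For $f(u)=u^2$ and $d=2,3$, the solutions given by the $H^1$ well-posedness theory [F, HK] are suitable.*

*(c) If $(d-2)p\le d$, in particular if $d\le4$, every distributional solution in $C_tL^2\cap L^\infty_tH^1$ satisfies (S2).*

Uniqueness is not claimed. The main theorem holds for every suitable solution.

**Theorem 2.** *Let $d\ge2$, $1<p<1+4/d$ and $a=\frac1{10}\min(1,p-1)$. There are $\delta_0,C>0$ such that, if $\delta:=\|u_0-Q\|_{H^1}\le\delta_0$, every suitable solution has the form*
$$u(t,x)=\big(Q_{c(t)}+v(t)\big)(x-\rho(t)),\qquad c,\rho\in C^1,$$
*with the following properties.*

*(i) $\sup_{t\geq 0}(\|v\|_{H^1}+|c-1|)\le C\delta$, and*
$$\int_0^\infty\Big(\|\operatorname{sech}(ax_1)v\|_{H^1}^2+|\dot\rho-ce_1|^2+|\dot c|\Big)dt\le C\delta^2 .$$

*(ii) As $t\to\infty$, $c(t)\to c_+$ and $\dot\rho(t)\to c_+e_1$ for some $c_+>0$.*

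*Moreover, given $\beta>0$ and $0\le\vartheta<\pi/3$, if $\delta$ is small enough in terms of $\beta$ and $\vartheta$, then as $t\to\infty$:*

*(iii) $\|u(t)-Q_{c_+}(\cdot-\rho(t))\|_{L^2(x_1>\beta t-|x'|\tan\vartheta)}\to0$;*

*(iv) $\|u(t)-Q_{c_+}(\cdot-\rho(t))\|_{H^1(x_1>\beta t)}\to0$.*

Condition (S3) is used only for (iv). Scaling and translation give the same result near any $Q_{c_0}(\cdot-x_0)$. The theorem covers the whole subcritical range, and it removes the numerical input from the two known cases.

Its spectral ingredient uses nothing about $Q$ except exponential decay.

**Theorem 3.** *Let $d\ge2$, and let $V$ be real and measurable with $|V(x)|\le Ce^{-\kappa|x|}$, $\kappa>0$. Let $0\le a<\min(1,\kappa/2)$ and $\tau\in\mathbb R\setminus\{0\}$. If $e^{ax_1}w\in L^2$ and*
$$\partial_1(-\Delta+1-V)w=i\tau w$$
*in distributions, then $w=0$.*

It also extends the linear Liouville theorem of [CMPS] to all dimensions and to every power for which $Q$ exists.

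**Corollary 4.** *Let $d\ge2$, $p>1$, $(d-2)p<d+2$ and $0<a<\min(1,\frac{p-1}2)$. If $\partial_t\eta=\partial_1L\eta$ on $\mathbb R\times\mathbb R^d$ and $e^{ax_1}\eta\in L^\infty(\mathbb R;L^2)$, then $\eta$ is a time-independent linear combination of $\partial_1Q,\dots,\partial_dQ$.*

### 1.3 Method

The nonlinear argument uses the key idea of [CM]. A virial inequality bounds a local $H^1$ norm by a more localized $L^2$ norm. That norm is bounded by Kato smoothing, after a cutoff has tamed the nonlinearity. A second virial inequality, placed ahead of the soliton, controls the commutator with the cutoff. The method has since been applied to other one-dimensional models; see [CDM] and its references.

The Jost functions used in [CM] are unavailable for $d\ge2$. We use instead a one-sided cutoff at $x_1=A$ and a smoothing estimate in the exponentially weighted spaces of [PW2]. The commutator then costs a factor $e^{aA}$, while the second virial inequality gains $e^{-2aA}$. Weighted spaces and virial estimates were combined in a different way by Mizumachi and Tzvetkov [MT]. The monotonicity weights, including the oblique ones, come from [MM, CMPS].

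To prove Theorem 3, we show that the Fourier transform of $Vw$ vanishes on the real characteristic surface, and we continue this vanishing along the complex surface. Continuation of this kind appears in Kuchment and Vainberg [KV]. The scheme of superexponential decay followed by unique continuation is that of Froese and Herbst [FH]. The difficulty here is that $\kappa$ can be arbitrarily small, so the domain of analyticity grows only in small steps. We construct explicit paths on the complex surface that stay within this growing domain.

### 1.4 Standard facts

We use the following properties of the ground state [W, K, CGNT]. It is smooth and strictly radially decreasing, and
$$|\partial^\alpha Q|\lesssim_\alpha Q\lesssim e^{-|x|},\qquad\ker L=\operatorname{span}\{\partial_jQ\},\qquad L\Lambda Q=-Q.$$
If $p<1+4/d$, then $\langle\Lambda Q,Q\rangle>0$ and
$$\langle Lv,v\rangle\gtrsim\|v\|_{H^1}^2\quad\text{whenever }v\perp Q,\partial_1Q,\dots,\partial_dQ.\tag{1.3}$$
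If $\varrho>0$ and $|\nabla\varrho|\lesssim\varrho$, Hölder's inequality and the embedding $H^1\subset L^{p+1}$, applied to $\sqrt\varrho\,y$, give
$$\int\varrho\,|z|^{p-1}y^2\lesssim\|z\|_{H^1}^{p-1}\int\varrho\,(|\nabla y|^2+y^2).\tag{1.4}$$
Finally, if $\nu_1=1$, then
$$|\xi|^2+2\xi_1\,\nu\cdot\xi\ge(2-|\nu|)|\xi|^2\qquad(\xi\in\mathbb R^d).\tag{1.5}$$

## 2. Proof of Theorem 3

By complex conjugation we may assume $\tau>0$. Write $\hat g(\zeta)=\int e^{-i\zeta\cdot x}g\,dx$, so that $\hat g(\cdot+i\theta)$ is the Fourier transform of $e^{\theta\cdot x}g$. Let $B_r\subset\mathbb R^d$ be the open ball of radius $r$ about $0$, and set
$$g=Vw,\qquad\Theta=\{\theta\in\mathbb R^d:e^{\theta\cdot x}w\in L^2\},\qquad\Omega=\Theta+B_\kappa .$$
The set $\Theta$ contains $ae_1$ and is convex by Hölder's inequality. The function $\hat g$ is holomorphic on $\mathbb R^d+i\Omega$. The $L^2$ and $L^\infty$ norms of $\hat g(\cdot+i\theta)$ are locally bounded for $\theta\in\Omega$.

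With $P(\zeta)=\zeta_1(1+\zeta\cdot\zeta)$, the equation reads
$$(P(\zeta)-\tau)\hat w(\zeta)=\zeta_1\hat g(\zeta)\qquad\text{on }\mathbb R^d+i\theta,\ \text{ for each }\theta\in\Theta.\tag{2.1}$$
We record two elementary facts:
$$\operatorname{Im}P(\xi+ise_1)=s(1-s^2+3\xi_1^2+|\xi'|^2),\tag{2.2}$$
$$|\zeta_1|\le|P(\zeta)|+2|\operatorname{Im}\zeta|.\tag{2.3}$$
For (2.3), note that $|\zeta_1|>2|\operatorname{Im}\zeta|$ implies $|\operatorname{Re}\zeta|\ge|\operatorname{Im}\zeta|$, hence $\operatorname{Re}(1+\zeta\cdot\zeta)\ge1$.

Define
$$\Sigma=\{\zeta\in\mathbb C^d:P(\zeta)=\tau\},\qquad\Gamma=\Sigma\cap\mathbb R^d .$$
On $\Gamma$ we have $0<\xi_1\le\tau$ and $\partial_{\xi_1}P>0$, and $\Gamma$ is a smooth graph $\xi_1=\gamma(\xi')$ over $\mathbb R^{d-1}$.

The set $\Sigma$ is a complex manifold. Indeed, $\zeta_1\neq0$ on $\Sigma$, so $\nabla P=0$ would force $\zeta'=0$ and $3\zeta_1^2=-1$. Then $P$ would be purely imaginary.

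### 2.1 Division by the symbol

**Lemma 2.1.** *Let $n$ be a unit vector with $n_1\ne0$. Let $I$ be an open interval such that the segment $In$ lies in $\Omega$ and meets $\Theta$. If $\hat g=0$ on $\Sigma\cap(\mathbb R^d+iIn)$, then $In\subset\Theta$.*

*Proof.* Write $\zeta=k+\mu n$, with $k\in n^\perp$ real and $\operatorname{Im}\mu\in I$. For fixed $k$, $P-\tau$ is a real cubic in $\mu$ with leading coefficient $n_1$. A multiple root of a real cubic is real. It therefore occurs only when $k$ is a critical value of the projection $\Gamma\to n^\perp$. By Sard's theorem the roots are simple for almost every $k$. For such $k$, the quotient $W=\hat g/(P-\tau)$ is holomorphic in $\mu$ on the strip $\operatorname{Im}\mu\in I$.

We use Malgrange's inequality. If $\Pi$ is a monic cubic and $W$ is holomorphic near the closed disc of radius $\varepsilon$ about $\mu$, then
$$\varepsilon^3|W(\mu)|\le\frac1{2\pi}\int_0^{2\pi}|\Pi W|(\mu+\varepsilon e^{i\phi})\,d\phi .$$
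This is the mean value inequality for $s\mapsto W(\mu+\varepsilon s)\,s^3\,\overline{\Pi(\mu+\varepsilon/\bar s)}$ on the unit disc.

Together with Minkowski's inequality, it shows that $\|W(\cdot+isn)\|_{L^2(\mathbb R^d)}$ is locally bounded for $s\in I$. By (2.3), $|\zeta_1W|\le|\hat g|+(\tau+2|s|)|W|$, so the same holds for $\zeta_1W$.

The Paley–Wiener theorem for a strip, in the variable $\mu$, gives a function $\tilde w$ with Fourier–Laplace transform $\zeta_1W$ and with $e^{sn\cdot x}\tilde w\in L^2$ for all $s\in I$. Applying (2.1) at a point of $In\cap\Theta$ gives $\tilde w=w$. ∎

### 2.2 Vanishing on the real surface

The next lemma is an analogue of a one-dimensional result of Pego and Weinstein [PW1].

**Lemma 2.2.** *We have $0\in\Theta$. Moreover, $\hat g$ vanishes on every connected component of $\Sigma\cap(\mathbb R^d+i\Omega)$ that meets $\Gamma$.*

*Proof.* We first show that $\hat g=0$ on $\Gamma$. If $a=0$, this holds because $\hat g$ is continuous and $\xi_1\hat g/(P-\tau)\in L^2(\mathbb R^d)$.

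Let $a>0$. Since $2a<\kappa$, we have $[-a,a]e_1\subset\Omega$. Put
$$Z(\zeta)=\frac{\zeta_1\,\hat g(\zeta)\,\overline{\hat g(\bar\zeta)}}{P(\zeta)-\tau}.$$
Parseval's identity and (2.1) give
$$(2\pi)^d\int V|w|^2=(2\pi)^d\int e^{ax_1}w\;\overline{e^{-ax_1}g}=\int_{\mathbb R^d}Z(\xi+iae_1)\,d\xi .$$
The left side is real and $\overline{Z(\zeta)}=Z(\bar\zeta)$. Hence the integrals of $Z$ over $\mathbb R^d\pm iae_1$ are equal.

Fix a real $\xi'$. By (2.2), the only possible pole of $Z$ in $|\operatorname{Im}\zeta_1|\le a$ is $\gamma(\xi')$, and $Z=O(|\zeta_1|^{-2})$ at infinity in this strip. The residue theorem gives
$$\int_{\mathbb R^{d-1}}\frac{\gamma(\xi')\,|\hat g(\gamma(\xi'),\xi')|^2}{1+3\gamma(\xi')^2+|\xi'|^2}\,d\xi'=0.$$
Since $\gamma>0$, we get $\hat g=0$ on $\Gamma$. By (2.2), Lemma 2.1 applies with $n=e_1$ and $I$ slightly larger than $[0,a]$. Thus $0\in\Theta$.

Near a point of $\Gamma$, the manifold $\Sigma$ is the graph of the holomorphic extension of $\gamma$. The holomorphic function $\hat g(\gamma(\zeta'),\zeta')$ vanishes for real $\zeta'$, hence for nearby complex $\zeta'$. The identity theorem on $\Sigma\cap(\mathbb R^d+i\Omega)$ finishes the proof. ∎

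### 2.3 Paths on the complex surface

For $\xi\in\Gamma$ and a unit vector $n$ with $n_1>0$, set
$$H(\xi,n)=\frac{\xi_1}{2n_1}-\xi\cdot n,\qquad D(\xi,n)=1+|\xi|^2-H(\xi,n)^2 .$$
Expanding both sides verifies that
$$P(\xi+\mu n)-\tau=n_1\,\mu\Big[\Big(\mu+\xi\cdot n+\frac{\xi_1}{2n_1}\Big)^2+D(\xi,n)\Big].\tag{2.4}$$
When $D\ge0$, we therefore obtain points
$$\zeta^\pm(\xi,n)=\xi+\mu_\pm n\in\Sigma,\qquad\mu_\pm=-\xi\cdot n-\frac{\xi_1}{2n_1}\pm i\sqrt D ,$$
with $\operatorname{Im}\zeta^\pm=\pm\sqrt D\,n$.

Conversely, every $\zeta\in\Sigma$ whose imaginary part is a nonzero multiple of $n$ has this form. Indeed, the real cubic $\mu\mapsto P(\operatorname{Re}\zeta+\mu n)-\tau$ has a real root. This gives a point $\xi\in\Gamma$ on the same complex line, and (2.4) applies.

**Lemma 2.3.** *If $0\le D(\xi,n)\le1$, then $\zeta^\pm(\xi,n)$ can be joined to $\Gamma$ by a path in $\Sigma$ along which $|\operatorname{Im}\zeta|$ does not increase.*

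*Proof.* The condition $D\le1$ means $|H|\ge|\xi|$. Since $\xi_1>0$, we also have $H>-|\xi|$. Thus $H\ge|\xi|>0$.

Because $d\ge2$, we can write $n=\cos\phi_0\,e_1+\sin\phi_0\,e$, where $e\perp e_1$ is a unit vector and $|\phi_0|<\pi/2$. Keep $\xi$ fixed and vary the angle. Then
$$H(\phi)=\frac{\xi_1}{2\cos\phi}-\xi_1\cos\phi-(\xi\cdot e)\sin\phi,$$
$$\frac{H'(\phi)}{\cos\phi}=\xi_1\tan\phi\,\Big(1+\frac1{2\cos^2\phi}\Big)-\xi\cdot e .$$
The last expression is strictly increasing on $(-\frac\pi2,\frac\pi2)$, and $H\to+\infty$ at both endpoints. So $H$ increases to $+\infty$ as $\phi$ moves from $\phi_0$ towards one of the endpoints. Along this motion $D$ decreases until it reaches $0$. At that moment $\zeta^\pm$ is real. ∎

**Lemma 2.4.** *$B_1\subset\Theta$.*

*Proof.* Suppose that $\{|\theta|\le r\}\subset\Theta$ for some $r\in[0,1)$, as is true for $r=0$. Put $r'=\min(1,r+\kappa)$, so that $B_{r'}\subset\Omega$.

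Let $n$ be a unit vector with $n_1>0$. By Lemmas 2.2 and 2.3, $\hat g$ vanishes at every $\zeta\in\Sigma$ with $\operatorname{Im}\zeta\in(-r',r')n$. Lemma 2.1 gives $(-r',r')n\subset\Theta$. By convexity, $B_{r'}\subset\Theta$. Finitely many iterations prove the lemma. ∎

To leave the unit ball we use a direction at angle exactly $\pi/3$ from $e_1$. For the rest of this section, let
$$n=\tfrac12e_1+\tfrac{\sqrt3}2e_2,\qquad n^*=\tfrac12e_1-\tfrac{\sqrt3}2e_2 .$$
Then $H(\xi,n)=\xi\cdot n^*$. Writing $\pi^*$ for the orthogonal projection onto $(n^*)^\perp$, we get
$$D(\xi,n)=1+|\pi^*\xi|^2\ge1.\tag{2.5}$$

**Lemma 2.5.** *$sn\in\Theta$ for all $s\ge0$.*

*Proof.* For real $\xi$,
$$n^*\cdot\nabla P(\xi)=\tfrac12\Big(1+(\sqrt3\,\xi_1-\xi_2)^2+\sum_{j\ge3}\xi_j^2\Big)\ge\tfrac12 .$$
Thus every real line parallel to $n^*$ meets $\Gamma$ exactly once, and does so transversally. So $\pi^*:\Gamma\to(n^*)^\perp$ is a diffeomorphism.

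Let $\zeta\in\Sigma$ have $\operatorname{Im}\zeta=s'n$ with $s'>0$, and write $\zeta=\zeta^+(\xi,n)$. Move $\xi$ in $\Gamma$ so that $\pi^*\xi$ shrinks linearly to $0$. By (2.5), $D$ decreases to $1$. Then continue along the path of Lemma 2.3. This joins $\zeta$ to $\Gamma$ within $\Sigma$, with imaginary parts in $\overline{B_1}\cup[0,s']n$.

Now suppose that $sn\in\Theta$ with $s>0$, as is true for $s<1$. Then $\Omega$ contains both $\overline{B_1}$ and $[0,s+\kappa)n$. By Lemma 2.2, $\hat g$ vanishes at every $\zeta\in\Sigma$ with $\operatorname{Im}\zeta\in(0,s+\kappa)n$. Lemma 2.1 gives $(0,s+\kappa)n\subset\Theta$. Iterating proves the lemma. ∎

### 2.4 Unique continuation

For $k\in n^\perp$, choose $\xi\in\Gamma$ on the line $k+\mathbb Rn$. At $\zeta=\xi+\mu n$, formula (2.4) gives
$$\frac{\zeta_1}{P(\zeta)-\tau}=\frac{\mu+2\xi_1}{\mu(\mu-\mu_+)(\mu-\mu_-)} .$$
We have $0<\xi_1\le\tau$, and $|\operatorname{Im}\mu_\pm|\ge1$ by (2.5). So the three residues have modulus at most $1+2\tau$, uniformly in $k$.

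On a horizontal line avoiding $\mu_0$, the function $(\mu-\mu_0)^{-1}$ is the Fourier transform of a one-sided exponential of modulus at most $1$. For all but countably many $s>0$, the line $\operatorname{Im}\mu=s$ avoids the poles for almost every $k$. Take such an $s$.

Write $x=rn+y$ with $y\in n^\perp$, and let $w_k(r)$, $g_k(r)$ be the Fourier transforms in $y$. Lemma 2.5, (2.1) and partial fractions give
$$e^{sr}|w_k(r)|\le3(1+2\tau)\int_{\mathbb R}e^{sr'}|g_k(r')|\,dr'\qquad\text{for a.e. }(r,k).$$
Put $M(r)=\|w(rn+\cdot)\|_{L^2(n^\perp)}$. By Minkowski's inequality and Plancherel's theorem,
$$K_s:=\operatorname*{ess\,sup}_re^{sr}M(r)\le C_0\int e^{-\kappa|r|}e^{sr}M(r)\,dr<\infty,$$
with $C_0$ independent of $s$.

Suppose $w\ne0$, and let $r_0\in(-\infty,\infty]$ be the supremum of the essential support of $M$. Choose $r_1<r_0$ with $C_0\int_{r_1}^{r_0}e^{-\kappa|r|}dr\le\frac12$. Splitting the integral at $r_1$ gives
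$$K_s\le\tfrac12K_s+C_0e^{sr_1}\int e^{-\kappa|r|}M(r)\,dr .$$
Hence $M(r)\le Ce^{s(r_1-r)}$ almost everywhere, with $C$ independent of $s$. Letting $s\to\infty$ gives $M=0$ for $r>r_1$, a contradiction. Theorem 3 is proved. ∎

## 3. The linearized flow

In this section $p$ and $a$ are as in Corollary 4, and $V=pQ^{p-1}$. Let $H^s_a$ have the norm $\|e^{ax_1}w\|_{H^s}$, and write $L^2_a=H^0_a$. Put
$$\mathcal A=\partial_1L=\mathcal A_0-\partial_1V,\qquad\mathcal A_0=\partial_1(1-\Delta),$$
where $\partial_1V$ denotes the operator $w\mapsto\partial_1(Vw)$.

### 3.1 The semigroup

The free flow $U_0(t)=e^{t\mathcal A_0}$ multiplies $\hat w(\xi+iae_1)$ by $e^{itP(\xi+iae_1)}$. By (2.2), this multiplier has modulus at most $e^{-\gamma_0(1+|\xi|^2)t}$, where $\gamma_0=a(1-a^2)$. Consequently
$$\|U_0(t)\|_{L^2_a\to L^2_a}\le e^{-\gamma_0t},\qquad\|U_0(t)\|_{H^{-1}_a\to L^2_a}\lesssim t^{-1/2}.$$
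Let $\mathcal DG(t)=\int_0^tU_0(t-s)G(s)\,ds$. Young's inequality in time, at each frequency, gives
$$\|\mathcal DG\|_{L^2(0,T;H^{s+2}_a)}\le\gamma_0^{-1}\|G\|_{L^2(0,T;H^s_a)}.\tag{3.1}$$

The operators $K(t)=U_0(t)\partial_1V$ on $L^2_a$ have norm $O(t^{-1/2})$ and are norm continuous for $t>0$. They are compact, because both $V$ and the Fourier multiplier vanish at infinity.

The equation $\partial_tw=\mathcal Aw$ is thus a Volterra equation with a locally integrable kernel. Its solutions are unique in $L^2(0,T;L^2_a)$. They are given by a $C_0$-semigroup $U(t)$ on $L^2_a$, whose generator acts as $\mathcal A$ in distributions, and
$$U(t)-U_0(t)=-\int_0^tK(t-s)U(s)\,ds .$$
Approximating $K$ in $L^1$ by step functions shows that this difference is compact.

We apply the theorem on quasi-compact semigroups [EN, §V.3]. It states that if some $U(t_0)$ is at distance less than $1$ from a compact operator, then the spectrum of the generator in $\operatorname{Re}\lambda\ge0$ consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover, if $\mathcal P$ is the sum of their spectral projections, then
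$$\|U(t)(1-\mathcal P)\|\lesssim e^{-\gamma_1t}\quad\text{for some }\gamma_1>0.\tag{3.2}$$

### 3.2 The eigenvalues

Theorem 3, with $\kappa=p-1$, excludes nonzero imaginary eigenvalues. Next,
$$\{w\in L^2_a:\mathcal Aw=0\}=\operatorname{span}\{\partial_jQ\}.\tag{3.3}$$
Indeed, $\partial_1$ and $1-\Delta$ are injective on each $H^s_a$. So $\mathcal Aw=0$ implies $Lw=0$. Since $Vw\in L^2\cap L^2_a$, it follows that $w=(1-\Delta)^{-1}Vw\in H^2$, and hence $w\in\ker L$.

*Proof of Corollary 4.* By uniqueness, $\eta(t)=U(t-s)\eta(s)$ for $s<t$. Letting $s\to-\infty$ in (3.2) gives $\eta=\mathcal P\eta$. Thus $\eta$ is a bounded solution on $\mathbb R$ of a finite-dimensional linear system. Such a solution is a sum of terms $e^{i\tau t}w_\tau$ with $\tau$ real and $\mathcal Aw_\tau=i\tau w_\tau$. Theorem 3 and (3.3) finish the proof. ∎

From now on, $p<1+4/d$. Let
$$\mathcal K=\operatorname{span}\{\Lambda Q,\partial_1Q,\dots,\partial_dQ\}.$$
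Since $\mathcal A\Lambda Q=-\partial_1Q$, this space is invariant under $U(t)$.

**Lemma 3.1.** *The range of $\mathcal P$ is contained in $\mathcal K$.*

*Proof.* Suppose first that $\mathcal Aw=\lambda w$ with $w\in L^2_a$ and $\operatorname{Re}\lambda>0$. Put $g=Vw$ and $\tau=-i\lambda$. By (2.2), $|P-\tau|\ge\operatorname{Re}\lambda$ when $\operatorname{Im}\zeta\in[0,a]e_1$. By (2.3), both $1/(P-\tau)$ and $\zeta_1/(P-\tau)$ are bounded there.

Since $g\in L^2\cap L^2_a$, equation (2.1) and the Paley–Wiener theorem give $w=\partial_1y$ with $w,y\in L^2\cap L^2_a$. Then $Lw=\lambda y$, so $w\in H^2$ and
$$\langle Lw,w\rangle=\lambda\int y\,\overline{\partial_1y}\ \in\ \mathbb R\cap i\lambda\mathbb R=\{0\}.$$
Also $\lambda\langle w,Q\rangle=-\langle w,L\partial_1Q\rangle=0$. Applying (1.3) to $w$ minus its projection on $\ker L$ gives $w\in\ker L$. Hence $\lambda w=0$, so $w=0$.

It remains to identify the generalized kernel. It suffices to show that $w\in L^2_a$ and $\mathcal Aw\in\mathcal K$ imply $w\in\mathcal K$. Let
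$$Y_j(x)=\int_{-\infty}^{x_1}\partial_jQ(s,x')\,ds .$$
Then $e^{-ax_1}Y_j\in H^3$ and $L\partial_1Y_j=0$, so $\langle\mathcal Aw,Y_j\rangle=0$.

Write $\mathcal Aw=b_0\Lambda Q+\sum_jb_j\partial_jQ$. Pairing with $Y_1=Q$ gives $b_0=0$. For $j\ge2$, pairing with $Y_j$ and using parity in $x_j$ gives
$$0=b_j\langle\partial_jQ,Y_j\rangle=\frac{b_j}2\int_{\mathbb R^{d-1}}\Big(\int_{\mathbb R}\partial_jQ\,dx_1\Big)^2dx'.$$
The integral is positive, since $\partial_jQ<0$ for $x_j>0$. So $b_j=0$ for $j\geq2$. Thus $\mathcal A(w+b_1\Lambda Q)=0$, and (3.3) gives $w\in\mathcal K$. ∎

### 3.3 Kato smoothing

Put $Z_0=Q$ and $Z_j=\partial_jQ$ for $1\le j\le d$. Write $L^2_T$ for $L^2(0,T)$.

**Proposition 3.2.** *Let $w\in C([0,T];L^2_a)$ solve $\partial_tw=\mathcal Aw+G+y$, where $G\in L^2_TH^{-2}_a$ and $y\in L^2(0,T;\mathcal K)$. Then, uniformly in $T$,*
$$\|w\|_{L^2_TL^2_a}\lesssim\|w(0)\|_{L^2_a}+\|G\|_{L^2_TH^{-2}_a}+\sum_{j=0}^d\|\langle w,Z_j\rangle\|_{L^2_T}.$$

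*Proof.* Set $w_1=\mathcal DG$ and $w_2=-\mathcal D\partial_1(Vw_1)$. By (3.1),
$$\|w_1\|_{L^2_TL^2_a}+\|w_2\|_{L^2_TH^1_a}\lesssim\|G\|_{L^2_TH^{-2}_a}.$$
The remainder $w_3=w-w_1-w_2$ solves
$$\partial_tw_3=\mathcal Aw_3-\partial_1(Vw_2)+y,\qquad w_3(0)=w(0).$$
In Duhamel's formula, the contribution of $y$ lies in $\mathcal K$. Since $V\in W^{1,\infty}$, estimate (3.2) and Lemma 3.1 give
$$\operatorname{dist}_{L^2_a}(w_3(t),\mathcal K)\lesssim e^{-\gamma_1t}\|w(0)\|_{L^2_a}+\int_0^te^{-\gamma_1(t-s)}\|w_2(s)\|_{H^1_a}ds .$$
The functionals $\langle\cdot,Z_j\rangle$ are bounded on $L^2_a$. They separate the points of $\mathcal K$, because $\langle\Lambda Q,Q\rangle\neq0$. Therefore
$$\|w\|_{L^2_a}\lesssim\operatorname{dist}_{L^2_a}(w,\mathcal K)+\sum_j|\langle w,Z_j\rangle|.$$
Taking $L^2_T$ norms completes the proof. ∎

## 4. Proof of Theorem 2(i)

Fix $a=\frac1{10}\min(1,p-1)$. For $|c-1|\le\frac1{10}$, the functions $Q_c$ and $Q_c^{p-1}$, and their derivatives in $x$ and $c$, are $O(e^{-8a|x|})$.

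Note that $p<3$, and that $p>2$ is possible only when $d\le3$. Let $\iota=1$ if $p>2$ and $\iota=0$ otherwise. Write $L_c=-\Delta+c-pQ_c^{p-1}$.

### 4.1 Modulation

By interpolation $u\in C_tL^{p+1}$, so the equation gives $u\in C^1_tH^{-3}$. Since $\langle\Lambda Q,Q\rangle\ne0$, the implicit function theorem gives $C^1$ parameters $c,\rho$ such that $v=u(\cdot+\rho)-Q_c$ satisfies
$$\langle v,Q_c\rangle=\langle v,\partial_jQ_c\rangle=0,\qquad1\le j\le d.\tag{4.1}$$
Initially $\|v\|_{H^1}+|c-1|\lesssim\delta$. The decomposition persists as long as $\|v\|_2+|c-1|$ stays below a small fixed number $\eta_0$.

On such a time interval, (S1) and the Gagliardo–Nirenberg inequality give $\|v\|_{H^1}\lesssim1$. By interpolation, $\|v\|_{p+1}+\iota\|v\|_3$ is small when $\eta_0$ is small. Conservation of mass gives $\|Q_c\|_2^2+\|v\|_2^2=\|u_0\|_2^2$, so $|c-1|\lesssim\delta+\|v\|_2^2$.

The function $Q_c$ is a critical point of $I_c=E+\frac c2\|\cdot\|_2^2$. By (S1) and Taylor's formula,
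$$\tfrac12\langle L_cv,v\rangle-C\int(|v|^{p+1}+\iota|v|^3)\le I_c(u_0)-I_c(Q_c)\lesssim\delta^2+|c-1|^2 .$$
With (1.3), rescaled, this gives
$$\|v\|_{H^1}+|c-1|\lesssim\delta.\tag{4.2}$$
By continuity in $L^2$, the decomposition and (4.2) hold for all $t\ge0$.

Set
$$m=\dot\rho-ce_1,\qquad S=m\cdot\nabla Q_c-\dot c\,\partial_cQ_c,$$
$$N=f(Q_c+v)-f(Q_c)-f'(Q_c)v,\qquad R=f(Q_c+v)-f(Q_c)-f(v).$$
Then
$$\partial_tv=\partial_1L_cv-\partial_1N+m\cdot\nabla v+S.\tag{4.3}$$
We use two local norms,
$$\ell(t)=\|e^{-2a|x|}v\|_2,\qquad h(t)=\|\operatorname{sech}(ax_1)v\|_{H^1},\qquad\ell\le h\lesssim\delta .$$

Considering separately the regions $|v|\le Q_c/2$ and $|v|>Q_c/2$, we obtain
$$|N|\lesssim|v|^p+\iota v^2,\qquad Q_c|N|\lesssim Q_c^{p-1}v^2+\iota Q_c|v|^p,\qquad|R|\lesssim Q_c^{p-1}|v|+\iota Q_c|v|^{p-1}.\tag{4.4}$$
If $\iota=1$, then $|v|^{p-1}\le|v|+v^2$, and $H^1\subset L^4$ gives $\|e^{-2a|x|}v^2\|_2\lesssim\delta h$. Hence, in all cases,
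$$\int Q_c|N|\lesssim\ell h,\qquad\|e^{6a|x|}R\|_2\lesssim\ell+\delta h .$$

Differentiate (4.1). The first condition gives $\dot c\,\langle\partial_cQ_c,Q_c-v\rangle=\langle N,\partial_1Q_c\rangle$. The others give $|m|\lesssim\ell+\int Q_c|N|+\delta(|m|+|\dot c|)$. Therefore
$$|\dot c|\lesssim\ell h,\qquad|m|\lesssim\ell,\qquad\|e^{6a|x|}R\|_2+\|e^{6a|x|}S\|_2\lesssim\ell+\delta h.\tag{4.5}$$
In particular $\dot\rho_1\ge3/4$ for small $\delta$.

### 4.2 The virial inequality

In the original frame write $u=q+z$, where $q=Q_c(\cdot-\rho)$ and $z=v(\cdot-\rho)$. With $R$ and $S$ translated in the same way,
$$\partial_tq=-\partial_1(\Delta q+f(q))-S,\qquad\partial_tz=-\partial_1(\Delta z+f(z)+R)+S.\tag{4.6}$$

**Lemma 4.1.** *Let $\psi$ be a weight with $\dot\sigma\ge\beta>0$, $b|\nu|\le2a$ and $8b^2|\nu|^2\le\beta$. Put $\omega(t)=\psi(t,\rho(t))$. If $\delta$ is small, then for all $T$,*
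$$\sup_{t\le T}\int\psi z^2+\int_0^T\!\!\int\psi'(|\nabla z|^2+z^2)\lesssim\int\psi(0)z(0)^2+\int_0^T\omega\,(\ell+\delta h)\,h\,dt .$$
*The constant and the smallness of $\delta$ depend only on $d,p,\beta$ and $|\nu|$.*

*Proof.* We have $z^2=u^2-(2uq-q^2)$. The derivative of $\int\psi(2uq-q^2)$ is obtained by testing (1.1) against $\psi q$. Subtracting it from (S2) gives
$$\Big[\int\psi z^2\Big]_0^t\le\int_0^t\Big(\Phi_\psi(z)+2\int\partial_1(\psi z)R+2\int\psi zS\Big).$$
The rearrangement of the integrand is an identity at fixed time. For $z\in C_c^\infty$ it follows from (4.6) by integration by parts. It extends to $z\in H^1$ because both sides are continuous on $H^1$; here $R\in L^2$ by (4.4).

By (1.2), $\partial_t\psi+|\nu|^2\psi'''\le-\frac\beta2\psi'$. With (1.4) and (1.5), this gives
$$\Phi_\psi(z)\le-\Big(\min\big(\tfrac\beta2,\,2-|\nu|\big)-C\delta^{p-1}\Big)\int\psi'(|\nabla z|^2+z^2).$$
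Also $|\nabla\psi|\le4a\psi$, so $\psi(t,x+\rho)\le\omega(t)e^{4a|x|}$. By (4.5) and the Cauchy–Schwarz inequality, the terms containing $R$ and $S$ are $O(\omega(\ell+\delta h)h)$. ∎

We apply the lemma twice, with $\nu=e_1$ and $\beta=\frac12$.

First take $b=a$ and $\sigma=\rho_1$. Then $\int\psi'(|\nabla z|^2+z^2)\simeq h^2$ and $\omega=1$. Absorbing the small term gives
$$\|h\|_{L^2_T}\lesssim\delta+\|\ell\|_{L^2_T}.\tag{4.7}$$

Next take $b=2a$ and $\sigma=\rho_1+A$, with $A\ge1$. Then $\omega\le2e^{-4aA}$, so uniformly in $A$,
$$\|v\|_{L^2_TL^2(A<x_1<A+1)}\lesssim\delta+e^{-2aA}\|h\|_{L^2_T}.\tag{4.8}$$

### 4.3 Closing the estimate

Fix a smooth $\chi_0:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Put $\chi=\chi_0(x_1-A)$ and $w=\chi v\in C_tL^2_a$. Below, only constants written $C_A$ depend on $A$.

Let $S_0=m\cdot\nabla Q-\dot c\,\Lambda Q\in\mathcal K$. By (4.3), $\partial_tw=\mathcal Aw+G_1+G_2+G_3+S_0$, where
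$$G_1=[\chi,\mathcal A]v,\qquad G_2=\chi\partial_1\big((L_c-L)v-N\big)+\chi\,m\cdot\nabla v,\qquad G_3=\chi S-S_0 .$$

*The commutator.* $G_1$ is a sum of terms $\partial^\alpha(c_\alpha v)$ with $|\alpha|\le2$. The coefficients $c_\alpha$ are bounded uniformly in $A$ and supported in $A\le x_1\le A+1$. By (4.8),
$$\|G_1\|_{L^2_TH^{-2}_a}\lesssim e^{aA}\delta+e^{-aA}\|h\|_{L^2_T}.$$

*The nonlinear terms.* We have $e^{ax_1}(\chi+|\partial_1\chi|)\le C_A\operatorname{sech}(ax_1)$. The operator $L_c-L$ is multiplication by a function of size $O(\delta)$, and $|m|\lesssim\delta$. For $s=p$, and also for $s=2$ if $\iota=1$, we have $L^{(s+1)/s}\subset H^{-1}$ and
$$\big\|\operatorname{sech}(ax_1)|v|^s\big\|_{(s+1)/s}\le\|v\|_{s+1}^{s-1}\|\operatorname{sech}(ax_1)v\|_{s+1}\lesssim\delta^{s-1}h .$$
With $\delta_*=\delta^{\min(1,p-1)}$, it follows from (4.4) that $\|G_2\|_{H^{-2}_a}\le C_A\delta_*h$.

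*The remaining terms.* By (4.1), (4.2), (4.5) and the decay of $Q_c$,
$$\|G_3\|_{L^2_a}+\sum_j|\langle w,Z_j\rangle|\lesssim(\delta+e^{-aA})h .$$
We also have $\|w(0)\|_{L^2_a}\le C_A\delta$ and $\ell\le\|w\|_{L^2_a}+e^{-aA}h$.

Proposition 3.2 and (4.7) now give
$$\|h\|_{L^2_T}\le C_A\delta+\big(Ce^{-aA}+C_A\delta_*\big)\|h\|_{L^2_T}.$$
The left side is finite by (4.2). Choose $A$ large, and then $\delta_0$ small, so that the bracket is at most $\frac12$. Letting $T\to\infty$ gives
$$\|h\|_{L^2(0,\infty)}\lesssim\delta.\tag{4.9}$$
Together with (4.2) and (4.5), this proves (i). ∎

## 5. Proof of Theorem 2(ii)–(iv)

Since $\dot c\in L^1$, $c(t)$ has a limit $c_+$. So it suffices to prove (iii) and (iv) for $z$. As $\beta$ is arbitrary, we may assume $\beta\le\frac14$ and prove them with $2\beta$ in place of $\beta$.

### 5.1 Convergence in $L^2$

Fix $\nu$ with $\nu_1=1$ and $|\nu|<2$. Put $b=\min(a,\sqrt{\beta/32})$ and
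$$\psi_r=\varphi_b(\nu\cdot x-\beta t-r),\qquad k_r(t)^2=\int\psi_r'(|\nabla z|^2+z^2).$$
The functions $\psi_r(0,x)$ and $\omega_r(t)=\psi_r(t,\rho(t))$ are bounded by $2$ and tend pointwise to $0$ as $r\to\infty$. Lemma 4.1, (4.9) and dominated convergence give
$$\sup_{t\ge0}\int\psi_rz^2+\int_0^\infty k_r^2\,dt\longrightarrow0\qquad(r\to\infty).\tag{5.1}$$
For $t\ge r/\beta$ we have $\psi_r\ge1$ on $\{\nu\cdot x>2\beta t\}$. Hence $\|z(t)\|_{L^2(\nu\cdot x>2\beta t)}\to0$.

Since $\tan\vartheta<\sqrt3$, there are finitely many $\nu'\in\mathbb R^{d-1}$ with $|\nu'|<\sqrt3$ such that $\max_{\nu'}\nu'\cdot x'\ge|x'|\tan\vartheta$ for all $x'$. The corresponding half-spaces, with $\nu=(1,\nu')$, cover the region in (iii). This proves (iii).

Take $\nu=e_1$ and $\beta=\frac14$. Since $\dot\rho_1\ge\frac34$, we get $\ell(t)\to0$. Then $m\to0$ by (4.5), which proves (ii).

### 5.2 Convergence in $H^1$

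Take $\nu=e_1$, and write $\psi,k,\omega$ for $\psi_r,k_r,\omega_r$. Put $j(t)^2=\int\psi'q^2$. Then $j^2\lesssim\omega$. Since $\dot\rho_1-\beta\ge\frac12$, integrating first in $t$ gives $\int_0^\infty j^2dt\lesssim1$, uniformly in $r$.

We claim that, for almost every $t$,
$$\Psi_\psi(u)-\Psi_\psi(q)\le C(k^2+jk).\tag{5.2}$$
We use (1.2), the bounds $|\partial^\alpha q|\lesssim q\lesssim1$, and $\int\psi'|z|^{p+1}\lesssim k^2$. The terms of $\Psi_\psi$ are handled as follows.

1. The terms with $\partial_t\psi=-\beta\psi'$ and $\psi'''$ contribute $O(k^2+jk)$, because
$$|e(u)-e(q)|+|(\partial_1u)^2-(\partial_1q)^2|\lesssim q(|z|+|\nabla z|)+|\nabla z|^2+|z|^{p+1}.$$

2. Since $\Delta q+f(q)=cq$, convexity gives
$$-\tfrac12(\Delta u+f(u))^2+\tfrac12(cq)^2\le-cq\,\big(\Delta z+f(u)-f(q)\big).$$
Integrate the Laplacian by parts and use $q|f(u)-f(q)|\lesssim q|z|+|z|^{p+1}$. The contribution is at most $C(k^2+jk)$.

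3. After an integration by parts in the cross term, $-|\nabla\partial_1u|^2+|\nabla\partial_1q|^2$ contributes $-\int\psi'|\nabla\partial_1z|^2+O(jk)$.

4. Considering $|z|\le q/2$ and $|z|>q/2$ separately,
$$|f'(u)(\partial_1u)^2-f'(q)(\partial_1q)^2|\lesssim q(|z|+|\partial_1z|)+|z|^{p+1}+(1+|z|^{p-1})(\partial_1z)^2 .$$
By (1.4), this contributes at most $C(k^2+jk)+C\delta^{p-1}\int\psi'|\nabla\partial_1z|^2$. The last term is absorbed by item 3.

This proves (5.2). Next, (4.6) gives
$$\frac d{dt}\int\psi e(q)=\Psi_\psi(q)+\int(c\psi q+\psi'\partial_1q)S=\Psi_\psi(q)+O\big(|m|j^2+|\dot c|\,\omega\big).$$
Here we used $\int\psi q\,m\cdot\nabla q=-\frac12m_1j^2$. The time integral of the error is at most
$$C\Big(\int_0^\infty|m|^2\omega\Big)^{1/2}+C\int_0^\infty|\dot c|\,\omega .$$
By (i) and dominated convergence, this tends to $0$ as $r\to\infty$.

Subtract the identity for $q$ from (S3). The initial term tends to $0$ as $r\to\infty$, so (5.1) and (5.2) give
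$$\limsup_{r\to\infty}\ \sup_{t\ge0}\int\psi_r\big(e(u)-e(q)\big)\le0 .$$
On the other hand, integrating $\psi\nabla q\cdot\nabla z$ by parts and using (1.4),
$$\int\psi\big(e(u)-e(q)\big)\ge\frac12\int\psi|\nabla z|^2-C\int\psi\,(q|z|+|z|^{p+1})\ge\frac14\int\psi|\nabla z|^2-C\Big(\int\psi z^2\Big)^{1/2}.$$
With (5.1), this shows that $\sup_t\int\psi_r|\nabla z|^2\to0$ as $r\to\infty$. As in §5.1, (iv) follows. ∎

## 6. Proof of Proposition 1

**Approximation.** Let $J$ be convolution with a smooth, even, nonnegative mollifier supported in $B_\varepsilon$. Define $f_\varepsilon$ by $f_\varepsilon(0)=0$, with $f_\varepsilon'$ equal to $f'$ truncated to $[-\varepsilon^{-1/2},\varepsilon^{-1/2}]$. Let $F_\varepsilon(s)=\int_0^sf_\varepsilon$. Consider
$$\partial_tu=-\partial_1\mu,\qquad\mu=\Delta u+Jg,\qquad g=f_\varepsilon(Ju),\qquad u(0)=Ju_0 .$$
The map $u\mapsto\partial_1Jg$ is globally Lipschitz from $L^2$ to every $H^k$. So there is a global solution $u=u_\varepsilon$, which lies in $C^1_tH^k$ for all $k$.

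This solution conserves $\|u\|_2$ and the integral of $e_\varepsilon=\frac12|\nabla u|^2-F_\varepsilon(Ju)$. Since $|F_\varepsilon(s)|\le|s|^{p+1}$ and $p<1+4/d$, it is bounded in $H^1$ uniformly in $t$ and $\varepsilon$. In particular $\|g\|_{H^1}\lesssim\varepsilon^{-1/2}$.

**Mass.** Let $\psi$ be bounded with bounded derivatives. Using $\|[J,\psi]u\|_2\le\varepsilon\|\nabla\psi\|_\infty\|u\|_2$, we obtain
$$\begin{aligned}\frac d{dt}\int\psi u^2={}&\int(\partial_t\psi+\partial_1\Delta\psi)u^2-\partial_1\psi|\nabla u|^2-2\partial_1u\,\nabla\psi\cdot\nabla u\\&+2\int\partial_1\psi\,\big(g\,Ju-F_\varepsilon(Ju)\big)+O\big(\varepsilon^{1/2}\|\nabla\psi\|_\infty\big).\end{aligned}\tag{6.1}$$
Taking for $\psi$ a cutoff to the exterior of a ball gives, for $r\geq1$,
$$\int_{|x|>2r}u_\varepsilon(t)^2\le\int_{|x|>r}(Ju_0)^2+Ct/r .$$
Also $\partial_tu_\varepsilon$ is bounded in $H^{-2}$. By the Rellich and Arzelà–Ascoli theorems, a subsequence converges in $C([0,T];L^2\cap L^{p+1})$ for every $T$. At each time it also converges weakly in $H^1$. Call the limit $u$.

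By dominated convergence, at each time and with uniform bounds,
$$F_\varepsilon(Ju_\varepsilon)\to F(u)\text{ in }L^1,\qquad f_\varepsilon(Ju_\varepsilon)\to f(u)\text{ in }L^{\frac{p+1}p},\qquad f'_\varepsilon(Ju_\varepsilon)\to f'(u)\text{ in }L^{\frac{p+1}{p-1}}.$$
So $u$ solves (1.1) and satisfies (S1). For a weight, the gradient terms in (6.1) form a nonpositive quadratic form by (1.5). Weak lower semicontinuity therefore gives (S2).

**Energy.** Let $\psi$ be a weight with $\nu=e_1$. For $u=u_\varepsilon$, put
$$y=\sqrt{\psi'}\,\partial_1u,\qquad J^\pm=(\psi')^{\mp1/2}J(\psi')^{\pm1/2}.$$
By (1.2), $J^\pm=J+O(\varepsilon)$ as operators on $L^{p+1}$. Differentiation gives
$$\frac d{dt}\int\psi e_\varepsilon=\int\partial_t\psi\,e_\varepsilon-\int\big(\psi\mu+\psi'\partial_1u+[J,\psi]g\big)\partial_tu .$$
Substituting $\partial_tu=-\partial_1\mu$ and integrating by parts,
$$\begin{aligned}\frac d{dt}\int\psi e_\varepsilon={}&\int\partial_t\psi\,e_\varepsilon+\tfrac12\psi'''(\partial_1u)^2-\psi'\big(|\nabla\partial_1u|^2+\tfrac12\mu^2\big)\\&+\int f_\varepsilon'(Ju)\,J^+y\,J^-y-\int\mu\,\partial_1\big([J,\psi]g\big).\end{aligned}\tag{6.2}$$

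We have $|\partial_1([J,\psi]g)|\lesssim\varepsilon\psi'J(|g|+|\partial_1g|)$. So the last term of (6.2) is $O(\varepsilon^{1/2}\|\sqrt{\psi'}\mu\|_2)$. By the Gagliardo–Nirenberg inequality, the term before it is at most
$$C\|y\|_{p+1}^2\le\tfrac12\int\psi'|\nabla\partial_1u|^2+C.$$
Integrating (6.2) therefore bounds $y$ in $L^2_TH^1$ and $\sqrt{\psi'}\mu$ in $L^2_TL^2$, uniformly in $\varepsilon$.

Since $y$ converges in $L^2_TH^{-1}$, interpolation gives strong convergence in $L^2_T(L^2\cap L^{p+1})$. So the terms containing $\psi'''$ and $f_\varepsilon'$ converge, as do those containing $F_\varepsilon$. The remaining terms on the right of (6.2) are nonpositive quadratic forms, since $\partial_t\psi\le0$. The initial data converge strongly in $H^1$. Weak lower semicontinuity now gives (S3), which proves (a).

**Part (b).** These solutions are limits in $C([0,T];H^1)$ of smooth solutions. The smooth solutions satisfy (6.1) and (6.2) with $J=1$, $f_\varepsilon=f$ and no error terms. The same passage to the limit applies.

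**Part (c).** Here $f(u)\in L^\infty_tL^2$. Apply $J$ to (1.1), multiply by $2\psi Ju$ and integrate. The linear terms converge as $\varepsilon\to0$ because $u\in L^\infty_tH^1$. The nonlinear term satisfies
$$2\int\partial_1(\psi Ju)\,Jf(u)\longrightarrow2\int\partial_1(\psi u)f(u)=2p\int\psi'F(u).$$
So (S2) holds, with equality. ∎
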